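\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\setlist[enumerate]{label=\textup{(\alph*)}}

\begin{document}

\title[Singular continuous spectrum on the cubic lattice]
{Singular continuous spectrum for $\ell^p$-potentials on the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

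\begin{abstract}
We study Schr\"odinger operators on $\Z^d$, $d\ge3$, with real potentials in $\ell^p(\Z^d)$, and determine the exponent at which singular continuous spectrum appears. It equals $7/4$ for $d=3$ and $(2d+5)/6$ for $d\ge4$. Below this exponent asymptotic completeness holds. For every larger $p$ we construct a potential of arbitrarily small $\ell^p$-norm, bounded by $C/|x|$, with embedded singular continuous spectrum.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $d\ge 3$. This paper is concerned with the operator
\begin{equation}
H=\Delta+V,\qquad (\Delta f)(x)=\frac12\sum_{j=1}^d\bigl(f(x+e_j)+f(x-e_j)\bigr),
\end{equation}
on $\ell^2(\Z^d)$, where $e_1,\dots,e_d$ are the coordinate vectors and $V\in\ell^p(\Z^d)$, $p<\infty$, is real. Its essential spectrum is $[-d,d]$. We call $H$ \emph{asymptotically complete} if the strong limits $W^\pm=\lim_{t\to\pm\infty}e^{itH}e^{-it\Delta}$ exist and their ranges equal the orthogonal complement of the eigenvectors of $H$. This requires $\sigma_{\rm sc}(H)=\emptyset$. Our aim is to find the exponents $p$ for which it holds for all $V\in\ell^p(\Z^d)$.

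Three facts about continuous Schr\"odinger operators serve as a guide.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $V\in L^{(d+1)/2}(\R^d)$, Ionescu and Schlag \cite{IS} proved asymptotic completeness, and Koch and Tataru \cite{KT} excluded positive eigenvalues.
\item For each $p>(d+1)/2$ there are potentials in $L^p(\R^d)$ with a positive eigenvalue. See Ionescu and Jerison \cite{IJ}, and Frank and Simon \cite{FS}.
\item On the half-line, Kiselev \cite{Ki} showed that potentials of order $O(1/x)$ produce no singular continuous spectrum, while any slower decay allows it. Earlier examples in $L^2$ are due to Denisov \cite{De}.
\end{enumerate}

The eigenvalues in (ii) are compatible with asymptotic completeness. Singular continuous spectrum is not, and it is harder to produce in several dimensions. An embedded eigenfunction must emit no radiation, which is one condition for each point of the Fermi surface, and now a single potential has to meet these conditions at uncountably many energies. In $\R^d$ radial symmetry reduces the problem to (iii), with potentials that lie in $L^p$ for $p>d$. The lattice has no such symmetry.

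We show that the dividing exponent on $\Z^d$ is
\begin{equation}
p_d=\begin{cases}7/4&\text{if } d=3,\\ (2d+5)/6&\text{if } d\ge4.\end{cases}
\end{equation}
Theorem~\ref{T1} gives asymptotic completeness below $p_d$. The main result is Theorem~\ref{T2}, which gives singular continuous spectrum for every $p>p_d$. As in \cite{Ki}, we repeatedly split approximate eigenvalues in two. To suppress the radiation, we add to each approximate eigenfunction a few plane waves with generic momenta of its own, and treat the potential as an unknown. Where these waves are present, the linearized eigenvalue equations can be solved locally. The only obstruction is the orthogonality of eigenfunctions with nearby energies, and the estimates are uniform as two energies merge.

\medskip

Spectral theory for $\ell^p$-potentials on $\Z^d$ was studied by Korotyaev and M{\o}ller \cite{KM}. They proved that the ranges of $W^\pm$ equal the absolutely continuous subspace for $p<6/5$ if $d=3$, and for $p<3d/(2d+1)$ if $d\ge4$. For potentials of arbitrary size they excluded singular continuous spectrum when $d\ge5$ and $p<3d/(2d+4)$. For $d\ge4$, Tadano and Taira \cite{TT} extended the underlying resolvent bounds to $p\le d/3$, and Taira \cite{Ta1} identified the ranges of $W^\pm$ for these $p$.

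Sharp resolvent bounds for $d=3$ are due to Taira \cite{Ta2}; see also Cuenin and Schippa \cite{CS}. For $d\ge5$, Chen \cite{Ch} recently proved that bounds uniform in the energy hold exactly for $p\le(d+2)/3$. The exponent $(2d+5)/6$ appears in his estimates away from the exceptional energies. Failure of a resolvent bound does not by itself give singular continuous spectrum, and we know of no earlier example of such spectrum for a potential in $\ell^p(\Z^d)$ with $p<d$.

Under pointwise short-range assumptions, singular continuous spectrum was excluded by Boutet de Monvel and Sahbani \cite{BS}. The link between the examples in (ii) and flat pieces of the Fermi surface was developed by Cuenin \cite{Cu}. The envelope in our Lemma~\ref{Lenv} is of the kind used in \cite{IJ,FS,Cu}. The principle that generic underdetermined linear systems can be solved locally goes back to Gromov \cite[Sect.~2.3.8]{Gr}.

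\subsection{Absence of singular continuous spectrum}

\begin{theorem}\label{T1}
Let $d\ge3$ and $1\le p\le p_d$, with $p<p_d$ if $d=5$. For every real $V\in\ell^p(\Z^d)$, the operator $H$ is asymptotically complete. In particular, $\sigma_{\rm sc}(H)=\emptyset$.
\end{theorem}

\begin{remark}
This is the easier half. The Fourier decay behind it is found in \cite{Ta2} for $d=3$ and in \cite{Ch} for $d\ge5$. The passage to the spectrum is a variant of Agmon's bootstrap, cf.\ \cite{IS}. We give a short proof, which also covers $d=4$.
\end{remark}

\subsection{Existence of singular continuous spectrum}

\begin{theorem}\label{T2}
Let $d\ge3$. There is a constant $C_0=C_0(d)$ with the following property. For every $p>p_d$, every $\varepsilon>0$ and every compact interval $J\subset(0,1)$ of positive length, there is a real potential $V$ such that
\begin{equation}
\|V\|_p<\varepsilon,\qquad |x|\,|V(x)|\le C_0,\qquad \sigma_{\rm sc}(H)\cap J\ne\emptyset.
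\end{equation}
\end{theorem}

\begin{remarks}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For $d\ne5$, asymptotic completeness therefore holds for all real $V\in\ell^p(\Z^d)$ if and only if $p\le p_d$. The only case left open is $d=5$, $p=5/2$.
\item In contrast with (iii), Coulomb decay does not exclude singular continuous spectrum on $\Z^d$. Any faster power does, by \cite{BS}.
\item We may assume $p<d$ in Theorem~\ref{T2}. Then $W^\pm$ exist by Cook's method, since $\|e^{-it\Delta}f\|_\infty=O(|t|^{-d/2})$ for a dense set of $f$. The singular continuous spectrum is thus embedded in absolutely continuous spectrum.
\end{enumerate}
\end{remarks}

We conclude with the notation used in momentum space. For a function $\eta$ on $\T^d=(\R/2\pi\Z)^d$, the multiplier $\eta(D)$ acts by $\eta(D)e^{ik\cdot x}=\eta(k)e^{ik\cdot x}$. Then $\Delta=h(D)$, and we set
\begin{equation}
h(k)=\sum_{j=1}^d\cos k_j,\qquad \Sigma_\lambda=h^{-1}(\lambda),\qquad R_0(z)=(\Delta-z)^{-1}.
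\end{equation}
All critical values of $h$ are integers. We write $S_j=e^{iD_j}$ for the shifts, $\nabla^j$ for any $j$-fold lattice difference, $\|\cdot\|$ for the $\ell^2$-norm, $(f,g)=\sum_x\overline{f(x)}g(x)$, and $B_r=\{x:|x|\le r\}$.

\subsection{Plan of the paper}
Theorem~\ref{T1} is proved in Section~\ref{Sabs}. Section~\ref{Smom} selects the momenta for the construction, Section~\ref{Sapp} builds approximate solutions from them, and Section~\ref{Slin} solves the linearized equations. These tools are combined in Section~\ref{Ssc} to prove Theorem~\ref{T2}. Appendix~\ref{AppA} treats the Fermi surfaces, and Appendix~\ref{AppB} contains a weighted estimate for Coulomb-type potentials.

\section{Schr\"odinger operators below the critical exponent}\label{Sabs}

Let $p$ and $V$ be as in Theorem~\ref{T1}. We may assume $p>1$. Put $q=2p/(p-1)$, so that $1/q'-1/q=1/p$.

\begin{lemma}\label{Lres}
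Let $I\subset\R\setminus\Z$ be a compact interval. The operators $R_0(z)\colon\ell^{q'}\to\ell^q$ with $\Re z\in I$, including the boundary values $R_0(\lambda\pm i0)$, are uniformly bounded.
\end{lemma}

\begin{proof}
By \cite[Thm.~1.2]{Ta1}, this bound holds with $1/q'-1/q=1/(s+1)$ if the Fourier transforms of smooth densities on $\Sigma_\lambda$ are $O(|x|^{-s})$, uniformly in $\lambda\in I$. Proposition~\ref{Pdecay} gives this with $s=p-1$.
\end{proof}

\begin{lemma}\label{Lboot}
Let $\lambda\in\R\setminus\Z$. If $\psi\in\ell^q$ and $\psi=-R_0(\lambda+i0)V\psi$, then $\psi\in\ell^2$.
\end{lemma}

\begin{proof}
Put $f=V\psi\in\ell^{q'}$. The form $\Im R_0(\lambda+i0)$ is bounded and non-negative on $\ell^{q'}$. It vanishes at $f$, because $(V\psi,\psi)$ is real. Hence $\psi=-R_0(\lambda\pm i0)f$ for both signs.

Let $\eta$ be a smooth cutoff to a small neighbourhood of $k\in\Sigma_\lambda$, and let $v=\nabla h(k)$. By non-stationary phase in
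\[
\eta(D)R_0(\lambda\pm i0)=\pm i\int_0^\infty e^{\pm it(\lambda-\Delta)}\eta(D)\,dt,
\]
the kernel of this operator decays rapidly outside the cone of half-angle $\pi/6$ about $\pm v$. If $|x|>r$, $\pm x\cdot v\le0$ and $|y|\le r/10$, then $x-y$ lies outside that cone. We use the upper sign where $x\cdot v\le0$ and the lower sign elsewhere. For cutoffs vanishing near $\Sigma_\lambda$, the kernel decays rapidly in all directions. Summing over a partition of unity and using Lemma~\ref{Lres}, we find that $a(r)=\|\one_{|x|>r}\psi\|_q$ satisfies
\[
a(r)\le C\|\one_{|x|>r/10}V\|_p\,a(r/10)+C_Mr^{-M}
\]
for all $M$. The first coefficient tends to zero, so $a(r)=O(r^{-M})$ for all $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Write $V=wUw$ with $0<w\in\ell^{2p}$ and $|U|\le1$. Approximating $w$ by finitely supported sequences and using Lemma~\ref{Lres}, we see that $G(z)=wR_0(z)w$ is compact and extends norm continuously from the upper half-plane to $\R\setminus\Z$.

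Let $\mathcal E$ consist of the integers and of those $\lambda$ for which $1+UG(\lambda+i0)$ is not invertible. This set is closed. If $\varphi\ne0$ lies in the kernel of that operator, then $\psi=-R_0(\lambda+i0)w\varphi$ satisfies $V\psi=w\varphi\neq0$ and $H\psi=\lambda\psi$. By Lemma~\ref{Lboot}, $\lambda$ is an eigenvalue. Thus $\mathcal E$ is countable.

Over each compact interval disjoint from $\mathcal E$, both $G(z)$ and
\[
w(H-z)^{-1}w=G(z)(1+UG(z))^{-1}
\]
are bounded. By \cite[Thms.~XIII.20, XIII.30 and XIII.31]{RS}, the spectrum of $H$ in such an interval is absolutely continuous, and the local wave operators exist and are complete. Exhausting $\R\setminus\mathcal E$ by such intervals proves the theorem.
\end{proof}

\section{Choice of momenta}\label{Smom}

From now on $p>p_d$ and $J\subset(0,1)$ are fixed. Let $E_1,\dots,E_n$ be algebraically independent points of the interior of $J$. With each $E_\nu$ we associate two \emph{modes} $(\nu,1)$ and $(\nu,2)$, called \emph{twins}. For either of them we put $E_\sigma=E_\nu$. The letter $\sigma$ denotes an arbitrary mode, and $\alpha=(\nu,1)$, $\beta=(\nu,2)$ denote twins.

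The \emph{main momentum} $k_\sigma\in\Sigma_{E_\sigma}$ of $\sigma=(\nu,j)$ has $j$-th coordinate $\kappa_\nu=\arccos E_\nu$, and all its other coordinates equal $-\pi/2$. We also choose a set $\cA_\sigma^+$ of $2d+2$ points in
\[
\Sigma^\circ_{E_\sigma}=\Sigma_{E_\sigma}\cap(0,\pi/2)^d.
\]
The elements of $\cA_\sigma=\cA_\sigma^+\cup(-\cA_\sigma^+)$ are the \emph{auxiliary momenta} of $\sigma$. The unions over all modes are denoted by $\cA^+$ and $\cA$.

A \emph{word} $m$ is a formal integer combination of the main momenta and the points of $\cA^+$. Its value in $\T^d$ is $\theta(m)$. A word is \emph{simple} if it is plus or minus a single momentum. Its degree in $\sigma$ is the sum of the coefficients of the momenta of $\sigma$. It is \emph{even} if all its degrees are even, and of \emph{type} $\sigma$ if the degree in $\sigma$ is the only odd one.

\begin{lemma}\label{Lgen}
The auxiliary momenta can be chosen so that:
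\begin{enumerate}
\item $\theta(m)\ne0$ for all words $m\ne0$.
\item If $m$ is not simple, and either contains an auxiliary momentum or has type $\sigma$, then $h(\theta(m))\ne E_\sigma$.
\item Any $d$ of the vectors $\nabla h(a)$, $a\in\cA^+$, are linearly independent.
\item If $\zeta\in\T^d$ is not an auxiliary momentum of $\sigma$ or of its twin, then at least two points $a\in\cA_\sigma^+$ satisfy
\begin{equation}\label{free}
h(\zeta-a+b)\ne h(b)\qquad\text{for all } b\in\cA\setminus\{a\}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first a word $\sum m_\sigma k_\sigma$ in the main momenta. Put $P_j=\sum_\nu m_{(\nu,j)}\kappa_\nu$ and $s_j=\sum_\nu m_{(\nu,j)}$. Then
\[
\theta(m)=\bigl(P_1-\tfrac\pi2s_2,\ P_2-\tfrac\pi2s_1,\ -\tfrac\pi2(s_1+s_2),\ \dots,\ -\tfrac\pi2(s_1+s_2)\bigr).
\]
The numbers $e^{i\kappa_\nu}$ are algebraically independent, which gives (a). If $m$ has type $(\nu,1)$, then $h(\theta(m))=\pm\cos P_1\pm\sin P_2$. This can equal $\cos\kappa_\nu$ only if it does so identically in $\kappa_1,\dots,\kappa_n$. In that case $P_2\equiv0$ and $P_1\equiv\pm\kappa_\nu$, so $m$ is simple. Type $(\nu,2)$ is symmetric.

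We show that the remaining conditions hold for almost every choice. Suppose that $\sum_jF_j(\zeta_j)$, with $F_j$ real analytic, is constant on an open subset of $\Sigma_E^\circ$. In the coordinates $c_j=\cos\zeta_j$ this subset is open in the hyperplane $\sum c_j=E$, so $dF_j/dc_j=dF_l/dc_l$. Since $d\ge3$, the variables $c_j$ and $c_l$ are independent. Hence $F_j=t\cos+t_j$ for constants $t,t_j$. It follows that $\nabla h$ maps no open subset of $\Sigma_E^\circ$ into a proper linear subspace. It also follows, for $l\in\Z\setminus\{0\}$ and $E'>0$, that
\begin{equation}\label{rigid}
h(l\zeta+\theta)=E'\ \text{ on an open subset of }\Sigma_E^\circ
\ \Longrightarrow\ l=\pm1,\ \theta=0,\ E'=E.
\end{equation}
If $m$ contains an auxiliary momentum, the equation $\theta(m)=0$ leaves only finitely many values for it once the others are fixed. A non-zero analytic function vanishes only on a null set. Fubini's theorem therefore gives (a), then (b), and (c), almost everywhere.

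Suppose that (d) fails at $\zeta$. Then $2d+1$ points $a\in\cA_\sigma^+$ violate \eqref{free}, each with some $b=b(a)$. Select such points one at a time, and after selecting $a$ discard $\pm b(a)$. This yields $a_1,\dots,a_{d+1}$ such that the equation
\[
h(\zeta-a_l+b(a_l))=h(b(a_l))
\]
does not involve $a_{l+1},\dots,a_{d+1}$. By \eqref{rigid} and the assumption on $\zeta$, it confines $a_l$ to a set with empty interior when the other variables are fixed. This includes the case $b(a_l)=-a_l$.

All these sets are semialgebraic in the sines and cosines of the coordinates. For each of the finitely many patterns of selection, the corresponding set of pairs $(\zeta,\cA^+)$ thus has codimension at least $d+1$. Forgetting the $d$ variables $\zeta$ leaves a null set of choices of $\cA^+$.
\end{proof}

Fix such a choice. We now let the energies $\lambda=(\lambda_\sigma)$ vary in a small neighbourhood $\cU\subset J^{2n}$ of $(E_\sigma)$, so twins may have equal or different energies. The momenta move with them: $\kappa_\nu$ is replaced by $\arccos\lambda_\sigma$, and the cosines of the coordinates of $a\in\cA^+_\sigma$ are multiplied by $\lambda_\sigma/E_\sigma$. We shall use only finitely many words, and (d) only on compact sets. The corresponding inequalities hold uniformly on $\cU$ if $\cU$ is small enough.

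Below, $L$ is a large parameter. Unless stated otherwise, constants may depend on the data fixed so far, but \emph{not on $L$ or on $\lambda\in\cU$}.

\section{Approximate solutions}\label{Sapp}

We use the exponents and scales
\begin{equation}\label{scales}
\begin{gathered}
A=60d,\qquad N_0=3dA,\qquad N=3(N_0+d+2),\qquad \gamma=1-p_d/p,\\
L_1=L^{4d},\qquad L_2=L_1^5,\qquad L'=L_2^3=L^A.
\end{gathered}
\end{equation}
A sequence $c$, depending on $L$, is \emph{slow} if $\|\nabla^jc\|_\infty\le C_jL^{-j}$ for all $j\ge0$. It is \emph{negligible} if its $\ell^1$-norm is $O(L^{-\infty})$, that is, $O(L^{-M})$ for every $M$. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$.

\begin{lemma}\label{Lbeam}
Let $a$ be a main or auxiliary momentum of $\sigma$. Let $x^\perp$ be the projection of $x$ onto $\nabla h(a)^\perp$, and let $g$ be a fixed radial $C_0^\infty$-function on that space. There is a slow $c$ with $(\Delta-\lambda_\sigma)(ce^{ia\cdot x})=0$ such that:
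\begin{enumerate}
\item $c(x)=g(x^\perp/L)+O(L^{-\infty})$ if $|x|\le CL$ and $x^\perp/L\notin\supp\nabla g$.
\item For $j\ge0$ and $r\ge1$,
\[
|\nabla^jc(x)|\le C_jL^{1-j}|x|^{-1/2},\qquad
\|\one_{B_r}\nabla^jc\|\le C_jL^{-j}(rL^{d-1})^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be the unit normal at $a$. Near $a$, the surface $\Sigma_{\lambda_\sigma}$ consists of the points $a+\xi+\Gamma(\xi)e$ with $\xi\perp e$, where $\Gamma(\xi)=O(|\xi|^2)$. The Hessian of $\Gamma$ at $0$ is a non-zero multiple of the restriction of $\sum_j\xi_j^2\cos a_j$ to $e^\perp$, and this restriction is not zero for our momenta. Write $g(y)=\int e^{iy\cdot\xi}\hat g(\xi)\,d\xi$ and put
\[
c(x)=\int_{e^\perp}e^{ix^\perp\cdot\xi/L}\,e^{i(x\cdot e)\Gamma(\xi/L)}\,\hat g(\xi)\chi(L^{-1/2}\xi)\,d\xi .
\]
Then $ce^{ia\cdot x}$ is a superposition of plane waves of energy $\lambda_\sigma$. Moreover, $L^j\nabla^jc$ is an integral of the same form, with an amplitude bounded in Schwartz space. So $c$ is slow, and it suffices to prove (b) for $j=0$.

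For $|x|\le CL$, Taylor's formula expresses the second exponential as a polynomial in $\xi$, with bounded coefficients and constant term $1$, plus $O(L^{-M}(1+|\xi|)^{2M})$. The non-constant terms produce derivatives of $g$. This proves (a).

If $|x\cdot e|\ge|x|/2$, the pointwise bound follows from van der Corput's lemma in a direction in which $\Gamma$ has non-zero second derivative. Otherwise it follows by integration by parts. By Plancherel's theorem, $c$ and its derivatives have $L^2$-norm $O(L^{(d-1)/2})$ on every hyperplane orthogonal to $e$. Integration in $x\cdot e$ and Sobolev's inequality on unit cubes give the last bound.
\end{proof}

By Lemma~\ref{Lgen}(c) we can fix $T\ge10$ such that the cylinders of radius $10$ about the lines $\R\nabla h(a)$, $a\in\cA^+$, are disjoint outside $B_T$. For $a\in\cA^+$, let $c_a$ be given by Lemma~\ref{Lbeam} with a profile such that $g(y)=0$ for $|y|\le2$ and $g(y)=1$ for $3\le|y|\le5T$. Put $c_{-a}=\overline{c_a}$ and
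\begin{equation}
Y_\sigma=\sum_{a\in\cA_\sigma}c_a\,e^{ia\cdot x}.
\end{equation}
This is a real solution of $(\Delta-\lambda_\sigma)Y_\sigma=0$, negligible on $B_L$.

The next lemma is where the value of $p_d$ enters. For $\sigma=(\nu,1)$, let $\kappa=\arccos\lambda_\sigma$, let $y_0$ be the mean of $x_2,\dots,x_d$, and put
\[
y_1=x_1+y_0\sin\kappa,\qquad z=(x_j-y_0)_{j\ge2},\qquad
\rho_\sigma=(y_0^2+y_1^4+|z|^{2l_d})^{1/2}.
\]
Here $l_3=4$, and $l_d=3$ for $d\ge4$. For $\sigma=(\nu,2)$, interchange $x_1$ and $x_2$. Since $p_d=3/2+(d-2)/l_d$, we have, for $t\ge1$ and $|x|\ge1$,
\begin{equation}\label{rho}
\#\{\rho_\sigma\le t\}\le Ct^{p_d},\qquad C^{-1}|x|\le\rho_\sigma(x)\le C|x|^4,
\end{equation}
with $C=C(d)$. Outside any fixed conic neighbourhood of the line $\R\nabla h(k_\sigma)$, the function $\rho_\sigma$ is bounded below by a multiple of $|x|^2$. These lines are different for different modes.

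\begin{lemma}\label{Lenv}
There is a slow function $0<\phi_\sigma\le1$, equal to $1$ on $B_{3L_1}$ and to a constant of size $O(L_2^{-N})$ outside $B_{L'/2}$, such that $L\phi_\sigma^{-1}\nabla\phi_\sigma$ is slow and
\[
(\Delta-\lambda_\sigma)(\phi_\sigma e^{ik_\sigma\cdot x})=\phi_\sigma b_\sigma e^{ik_\sigma\cdot x},\qquad
|\nabla^jb_\sigma|\le C(d,j)L^{-j}\rho_\sigma^{-1}\one_{\rho_\sigma\ge L_2/2}
\]
for each $j\ge0$ and large $L$.
\end{lemma}

\begin{proof}
Take
\[
\phi_\sigma=\exp\Bigl(-N\int_0^{\rho_\sigma}\bigl(\chi(s/L_2^2)-\chi(s/L_2)\bigr)\frac{ds}s\Bigr).
\]
Its values on $B_{3L_1}$ and outside $B_{L'/2}$ follow from \eqref{rho}. Give $y_0,y_1,z$ the weights $1,\frac12,\frac1{l_d}$. A derivative of $\phi_\sigma$ of total weight $s>0$ is $O(\phi_\sigma\rho_\sigma^{-s})$ and vanishes for $\rho_\sigma<L_2$. In particular, every derivative gains at least a factor $L^{-1}$.

Let $\sigma=(\nu,1)$. The variables dual to $y_0,y_1,z$ are $\xi_0=\nabla h(k_\sigma)\cdot\xi$, $\xi_1$ and $(\xi_j-\bar\xi)_{j\ge2}$. Here $\bar\xi=(\xi_0+\xi_1\sin\kappa)/(d-1)$ is the mean of $\xi_2,\dots,\xi_d$. The third-order Taylor polynomial of $h(k_\sigma+\xi)-\lambda_\sigma$ is
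\[
P(\xi)=\xi_0-\frac{\lambda_\sigma}2\xi_1^2+\frac{\sin\kappa}6\xi_1^3-\frac16\sum_{j\ge2}\xi_j^3.
\]
In the dual variables, all its monomials have weight at least $1$. For $d=3$ this uses $\xi_2^3+\xi_3^3=2\bar\xi^3+6\bar\xi(\xi_2-\bar\xi)^2$. By Taylor's formula, $\phi_\sigma b_\sigma$ equals $P(-i\partial)\phi_\sigma$ plus averages of fourth derivatives of $\phi_\sigma$ over unit segments. These also have weight at least $1$, and the estimates follow.
\end{proof}

We now find one potential that serves all modes to high accuracy.

\begin{proposition}\label{Pwkb}
There is $C_0=C_0(d)$ with the following property. Let $K$ be given, and let $\cU$ be small and $L$ large. Then there are real sequences $W$ and $X_\sigma$ such that:
\begin{enumerate}
\item $W$ is supported in $\{L_1/2\le|x|\le L'\}$, $|W|\le C_0/|x|$, and $\|W\|_p\le CL^{-\gamma}$.
\item $\|(\Delta+W-\lambda_\sigma)X_\sigma\|\le L^{-2K}$.
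\item $X_\sigma-Y_\sigma$ is negligible on $B_{4TL}$, and $|X_\sigma|\le CL_2^{-N}$ outside $B_{L'}$.
\item $X_\sigma$ is a sum of terms $ce^{i\theta(m)\cdot x}$ with $c$ slow, where $m$ runs through a fixed finite set of words of type $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c_\sigma$ be given by Lemma~\ref{Lbeam} for $k_\sigma$, with a profile equal to $1$ for $|y|\le5T$. We start from $W=0$ and
\[
X_\sigma^0=2\phi_\sigma\cos(k_\sigma\cdot x)+\chi(x/L_1)\bigl(Y_\sigma-2\Re(c_\sigma e^{ik_\sigma\cdot x})\bigr).
\]
This function satisfies (c) and (d).

Say that $c$ has \emph{order} $l$ if it is supported within a bounded distance of $\{L_1\le|x|\le L'/2\}$ and
\[
\bigl\||x|\nabla^jc\bigr\|_\infty+L^\gamma\|\nabla^jc\|_p\le C_jL^{-j-l},\qquad j\ge0.
\]
The order increases by one if we take a difference, or multiply by a function of order $0$ or by $\phi_\sigma^{-1}\nabla\phi_\sigma$. By Lemma~\ref{Lbeam}(b), the same holds for multiplication by $\chi(x/L_1)c_a$ or $\chi(x/L_1)c_\sigma$. A \emph{$\sigma$-sum of order $l$} is a finite sum $\phi_\sigma\sum_m c_me^{i\theta(m)\cdot x}$ over words of type $\sigma$, with coefficients of order $l$ and $c_{-m}=\overline{c_m}$. \emph{Even sums} are defined in the same way, with even words and without the factor $\phi_\sigma$.

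The error $(\Delta-\lambda_\sigma)X_\sigma^0$ is a $\sigma$-sum of order $0$. Indeed, $b_\sigma$ has order $0$ by \eqref{rho}. The other coefficients come from the commutator with $\chi(x/L_1)$ and have order $1$. To see this, use Lemma~\ref{Lbeam}(b): they are $O(LL_1^{-3/2})$ and have $\ell^2$-norm $O(L_1^{-1/2}L^{(d-1)/2})$. The case $p<2$ occurs only for $d=3$, where passing to the $\ell^p$-norm costs at most $CL_1^{3/14}$. In all cases the $\ell^p$-norm is $O(L^{-2})$, and each difference gains $L^{-1}$.

Suppose inductively that $W$ is an even sum of order $0$, that $X_\sigma-X_\sigma^0$ is a $\sigma$-sum of order $0$, and that $(\Delta+W-\lambda_\sigma)X_\sigma$ is a $\sigma$-sum of order $l$, for every $\sigma$. We raise the order in two steps.

First, the simple words in the error of $\sigma$ give terms $2\phi_\sigma\Re(ce^{ia\cdot x})$ with $a\in\cA_\sigma^+\cup\{k_\sigma\}$. For each such term, add
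\[
-2\Re\bigl(c\,e^{i(a+k_\sigma)\cdot x}\bigr)
\]
to $W$. Its product with $2\phi_\sigma\cos(k_\sigma\cdot x)$ cancels the given term and creates the non-simple words $\pm(a+2k_\sigma)$. Its product with the main term of another mode $\sigma'$ contains only non-simple words of type $\sigma'$. Its products with all remaining terms have order $l+1$.

Second, for each error term $\phi_\sigma ce^{i\theta(m)\cdot x}$ with $m$ not simple, subtract
\[
\frac{\phi_\sigma c\,e^{i\theta(m)\cdot x}}{h(\theta(m))-\lambda_\sigma}
\]
from $X_\sigma$. The denominator is bounded away from zero by Lemma~\ref{Lgen}(b). The new errors contain either a difference of $\phi_\sigma c$ or a factor $W$. Thus all errors now have order $l+1$.

A finite number of steps, independent of $L$, gives (b), while (c) and (d) persist. Finally,
\[
W=-2\sum_\sigma\Re\bigl(b_\sigma e^{2ik_\sigma\cdot x}\bigr)+\text{an even sum of order }1.
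\]
At each point of $\supp W$, all but one of the numbers $|x|/\rho_\sigma(x)$ are $O(L_1^{-1})$. The remaining one is at most $C(d)$. This gives (a) for large $L$, with $C_0$ depending only on $d$.
\end{proof}

With this $C_0$, let $\tau$ and $r_0$ be the constants of Lemma~\ref{Lcarl}. From now on we fix
\begin{equation}\label{K}
K=A(N_0+2\tau+4).
\end{equation}

\section{The linearized equations}\label{Slin}

Put $\Omega_s=\{x:\bigl||x|-2TL\bigr|\le sTL\}$. We want to solve the equations $(\Delta-\lambda_\sigma)u_\sigma+wY_\sigma=f_\sigma$ inside such a shell, with the same $w$ for all modes. For twins, a real finitely supported solution must satisfy
\[
(f_\alpha,Y_\beta)-(f_\beta,Y_\alpha)=(\lambda_\beta-\lambda_\alpha)\bigl[(u_\alpha,Y_\beta)+(Y_\alpha,u_\beta)\bigr].
\]
The next lemma shows that, up to negligible errors, there is no other obstruction.

\begin{lemma}\label{Llin}
Fix $\frac14\le s<s'\le\frac12$. Let $f_\sigma$ be real sequences supported in $\Omega_s$, and let $g_\nu$ be real numbers, with $\|f_\sigma\|\le1$ and $|g_\nu|\le1$. Put
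\begin{equation}\label{mu}
\mu_\nu=(f_\alpha,Y_\beta)-(f_\beta,Y_\alpha)-(\lambda_\beta-\lambda_\alpha)g_\nu .
\end{equation}
There are real $u_\sigma$ and $w$, supported in $\Omega_{s'}$ and of norm at most $CL^d$, such that
\begin{align}
\|(\Delta-\lambda_\sigma)u_\sigma+wY_\sigma-f_\sigma\|&\le C\max_\nu|\mu_\nu|+O(L^{-\infty}),\label{lin1}\\
(u_\alpha,Y_\beta)+(Y_\alpha,u_\beta)&=g_\nu+O(L^{-\infty}).\label{lin2}
\end{align}
\end{lemma}

\begin{proof}
We work modulo negligible sequences and allow complex values. At the end we take real parts and restrict to $\Omega_{s'}$.

A sequence $f$ is \emph{located} in a set if, for every fixed $\delta>0$, it is negligible outside the $\delta L$-neighbourhood of that set. It \emph{has frequencies} in a compact set $Q$ if $\eta(D)f$ is negligible for every smooth $\eta$ vanishing near $Q$. Smooth Fourier multipliers and multiplication by slow functions preserve both properties. All sequences constructed below are located in a fixed shell smaller than $\Omega_{s'}$.

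Choose a bounded number of slow functions $\vartheta_\iota$ with sum $1$ on $\Omega_{3/4}$, whose supports meet $\Omega_{3/4}$ and have diameter at most $L$. Call $a\in\cA$ \emph{available} for $\iota$ if $c_a-1$ is negligible on the $L$-neighbourhood of $\supp\vartheta_\iota$. By the choice of $T$, all momenta except at most one pair $\pm a$ are available.

A term in the equation for $\sigma$ is \emph{harmless} if its frequencies stay away from $\Sigma_{E_\sigma}$. A smooth multiplier writes it as $(\Delta-\lambda_\sigma)u$. This $u$ has frequencies away from the momenta of the twin, so it does not contribute to \eqref{lin2}. We may therefore ignore harmless terms. By Lemma~\ref{Lgen}(b), we can fix a small $\delta_0>0$ such that all non-simple sums of three auxiliary momenta have distance at least $4\delta_0$ from all $\Sigma_{E_\sigma}$. Put $\eta(\xi)=\chi(2\xi/\delta_0)$.

\emph{Step 1: reduction to $g_\nu=\mu_\nu=0$.}
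Let $e=\one_{\Omega_{1/8}}Y_\beta/\|\one_{\Omega_{1/8}}Y_\beta\|^2$. Then $(e,Y_\beta)=1$ and $\|e\|\le CL^{-d/2}$, while $|\mu_\nu|\le CL^{d/2}$. Include $g_\nu e$ in $u_\alpha$, accept $\mu_\nu e$ as an error, and replace $f_\alpha$ by $f_\alpha-g_\nu(\Delta-\lambda_\alpha)e-\mu_\nu e$. We may thus assume that $\|f_\sigma\|\le C$, $g_\nu=0$ and
\begin{equation}\label{compat}
(f_\alpha,Y_\beta)=(f_\beta,Y_\alpha).
\end{equation}

Split off from $f_\sigma$ the pieces $\eta(D-b)f_\sigma$, where $b$ runs through the auxiliary momenta of $\sigma$ and of its twin. Steps 2, 3 and 4 treat, in this order, the remainder, the pieces at the momenta of $\sigma$, and the pieces at the momenta of the twin.

\emph{Step 2: the remainder.}
By partitions of unity, it suffices to treat a piece $f$ located in $\supp\vartheta_\iota$, with frequencies in a small ball about a point $\zeta$ as in Lemma~\ref{Lgen}(d). One of the two points $a$ satisfying \eqref{free} is available. Take $w=e^{-ia\cdot x}f$. In the products $wY_{\sigma'}$, the term with momentum $a$ equals $f$. All other terms, in all modes, are harmless by \eqref{free}.

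\emph{Step 3: frequencies near $b\in\cA_\sigma$.}
For a piece $f$ located in $\supp\vartheta_\iota$, choose an available $a\in\cA_\sigma\setminus\{\pm b\}$, and again take $w=e^{-ia\cdot x}f$. The word $b-a+a'$ is simple only for $a'=a$ and $a'=-b$. The first gives $f$. The second gives an unwanted term $f'$ in the same equation, with frequencies near $-a$. We cancel it by adding $-e^{-ia\cdot x}f'$ to $w$. This creates only harmless terms, because $-2a+a'$ is simple only for $a'=a$.

\emph{Step 4: frequencies of the twin.}
In this step $a$ runs through $\cA_\alpha$ and $b$ through $\cA_\beta$. Put
\[
f^b=\eta(D)(e^{-ib\cdot x}f_\alpha),\qquad f^a=\eta(D)(e^{-ia\cdot x}f_\beta),\qquad
M=\sum_bc_{-b}f^b-\sum_ac_{-a}f^a.
\]
We must produce $\sum_be^{ib\cdot x}f^b$ in the equation for $\alpha$, and $\sum_ae^{ia\cdot x}f^a$ in the equation for $\beta$.

We first remove $M$. For large $L$ we have $\eta(D)c_a=c_a$ and $\eta(D)c_b=c_b$, so \eqref{compat} gives $\sum_xM(x)=0$. Join the points of a slightly enlarged shell to one base point by simple lattice paths near that shell. Summing $M$ along these paths, we get, modulo a negligible sequence,
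\[
M=\sum_{j=1}^d(S_j-1)F_j,\qquad \|F_j\|_\infty\le C\|M\|_1\le CL^{d/2},\qquad \|F_j\|\le CL^d.
\]
After applying $\chi(D/\delta_0)$, the $F_j$ have frequencies in $|\xi|\le2\delta_0$.

For each $\iota$, choose $d+1$ available momenta $b$ for which the vectors $(1,\nabla h(b))$ are independent. By Lemma~\ref{Lgen}(c), one can take $d$ available points of $\cA_\beta^+$ and the negative of one of them. Write
\[
h(b+\xi)-\lambda_\alpha=\lambda_\beta-\lambda_\alpha+\sum_jG_{bj}(\xi)(e^{i\xi_j}-1),\qquad G_{bj}(0)=-i\partial_jh(b).
\]
If $\delta_0$ was chosen small enough, the matrix with rows $(1,G_{b1},\dots,G_{bd})$ is uniformly invertible for $|\xi|\le3\delta_0$. Hence there are smooth functions $q^\iota_{bj}$, zero for the other $b$, such that on this ball
\begin{equation}\label{q}
\sum_bq^\iota_{bj}(\xi)=0,\qquad
\sum_bq^\iota_{bj}(\xi)\bigl(h(b+\xi)-\lambda_\alpha\bigr)=e^{i\xi_j}-1.
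\end{equation}
No division by $\lambda_\beta-\lambda_\alpha$ occurs here. Add to $u_\alpha$ the sequence
\[
\sum_be^{ib\cdot x}u^b,\qquad u^b=\sum_{\iota,j}q^\iota_{bj}(D)(\vartheta_\iota F_j).
\]
Only available momenta were used, so $c_{-b}u^b=u^b$. By the first identity in \eqref{q}, this addition does not contribute to \eqref{lin2}. It replaces $f^b$ by $f^b-(h(b+D)-\lambda_\alpha)u^b$. By the second identity, the new $M$ is negligible.

We now have $\sum_bc_{-b}f^b=\sum_ac_{-a}f^a=:Z$. Selecting one available $a$ and one available $b$ for each $\iota$, and summing the corresponding $\vartheta_\iota$, we obtain slow functions $\omega_a,\omega_b$ with $\sum_a\omega_ac_{-a}=\sum_b\omega_bc_{-b}=1$ on $\Omega_{3/4}$. Add to $w$ the sequence
\[
\sum_{a,b}e^{i(a+b)\cdot x}w_{ab},\qquad w_{ab}=\omega_af^b+\omega_bf^a-\omega_a\omega_bZ.
\]
Then $\sum_ac_{-a}w_{ab}=f^b$ and $\sum_bc_{-b}w_{ab}=f^a$, which gives the required terms in $wY_\alpha$ and $wY_\beta$. All other terms are harmless, since $a+b+a'$ is simple only for $a'=-a$ and $a'=-b$.

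Except for the construction of $F_j$, all operations above are bounded on $\ell^2$, uniformly in $L$ and $\lambda$. This gives the bound $CL^d$.
\end{proof}

\section{Schr\"odinger operators above the critical exponent}\label{Ssc}

\begin{definition}\label{Dsys}
An \emph{$L$-system} at the energies $(\lambda_\sigma)$ consists of a real potential $V$ and real sequences $\psi_\sigma$ such that:
\begin{enumerate}
\item $V$ is supported in $B_L\setminus B_{r_0}$, and $|V|\le C_0/|x|$.
\item $\psi_\sigma$ is supported in $B_{L^2+1}$, and $(\Delta+V-\lambda_\sigma)\psi_\sigma=0$ on $B_{L^2}$.
\item $\|\one_{|x|>L}\psi_\sigma\|\le L^{-N_0}$.
\item $|(\psi_\alpha,\psi_\beta)|\le L^{-N_0}$ for all twins.
\end{enumerate}
Some of the $\psi_\sigma$ may be zero.
\end{definition}

The following proposition passes from the scale $L$ to the scale $L'=L^A$.

\begin{proposition}\label{Pstep}
Let $E_1,\dots,E_n$ be as in Section~\ref{Smom}. There are a neighbourhood $\cU$ of $(E_\sigma)$ and a number $L_0$ with the following property. Let $L\ge L_0$, let $(V,\psi_\sigma)$ be an $L$-system at $\lambda\in\cU$ with $\|\psi_\sigma\|\le2$, and let $t_\sigma\in[L^{-1},1]$. Then there is an $L'$-system $(V',\psi'_\sigma)$ at the same energies such that $V'=V$ on $B_L$ and
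\[
\|V'-V\|_p\le L^{-\gamma/2},\qquad \bigl|\,\|\psi_\sigma'-\psi_\sigma\|-t_\sigma\bigr|\le L^{-1}.
\]
It satisfies \textup{(c)} and \textup{(d)} of Definition~\ref{Dsys} with the smaller bound $(L')^{-N_0-1}$.
\end{proposition}

\begin{proof}
Take $W$ and $X_\sigma$ from Proposition~\ref{Pwkb}, and put
\[
\epsilon_\sigma=\frac{t_\sigma}{\|\one_{B_{L'}}X_\sigma\|},\qquad
\Phi_\sigma=X_\sigma+\epsilon_\sigma^{-1}\one_{B_{2TL}}\psi_\sigma,\qquad U=0.
\]
For large $L$ we have $L^{-dA}\le\epsilon_\sigma\le1$. We shall modify $\Phi_\sigma$ and $U$ inside $\Omega_{1/2}$. Throughout, write
\begin{equation}\label{errors}
(\Delta+V+W+U-\lambda_\sigma)\Phi_\sigma=f_\sigma^0+f_\sigma,\qquad
g_\nu=\bigl(\Phi_\alpha,\chi(x/L')\Phi_\beta\bigr),
\end{equation}
where $f_\sigma^0=(\Delta+V+W-\lambda_\sigma)X_\sigma$ stays fixed. Since $X_\sigma$ is negligible on $B_L$, we have $\|f^0_\sigma\|\le2L^{-2K}$. Let $\mathsf e$ be the largest of the numbers $\|f_\sigma\|$ and $|g_\nu|$.

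\emph{The initial errors.}
Initially $f_\sigma$ is supported within distance $1$ of the sphere $|x|=2TL$, and $\|f_\sigma\|\le CL^{dA-N_0}$. The sum of a word of type $\alpha$ and a word of type $\beta$ is non-zero. Lemma~\ref{Lgen}(a), Proposition~\ref{Pwkb}(d) and summation by parts therefore give
\begin{equation}\label{osc}
\bigl(X_\alpha,\chi(x/L')X_\beta\bigr)=O(L^{-\infty}),\qquad
\bigl(X_\alpha,[\Delta,\chi(x/L')]X_\beta\bigr)=O(L^{-\infty}).
\end{equation}
By Definition~\ref{Dsys}(c),(d), the other contributions to $g_\nu$ are $O(L^{2dA-N_0})$. Hence $\mathsf e\le L^{-2d-2}$, and
\begin{equation}\label{small}
\|U\|+\|\one_{\Omega_1}(\Phi_\sigma-Y_\sigma)\|\le CL^{-d-2}.
\end{equation}

\emph{Reduction of the errors.}
Suppose that these two bounds hold, and that the $f_\sigma$ are supported in $\Omega_s$ with $\frac14\le s<\frac12$. Abbreviate $\chi'=\chi(x/L')$. By \eqref{errors},
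\[
(f_\alpha^0+f_\alpha,\chi'\Phi_\beta)-(f_\beta^0+f_\beta,\chi'\Phi_\alpha)
=(\lambda_\beta-\lambda_\alpha)g_\nu+(X_\alpha,[\Delta,\chi']X_\beta).
\]
We have $\|\chi'\Phi_\sigma\|\le CL^{dA}\le L^{K/2}$. Together with \eqref{osc} and \eqref{small}, this shows that the numbers \eqref{mu} satisfy
\[
|\mu_\nu|\le CL^{-d-2}\mathsf e+CL^{-3K/2}.
\]
By homogeneity, Lemma~\ref{Llin} provides $u_\sigma$ and $w$ of norm at most $CL^d\mathsf e$. Replace $\Phi_\sigma$ by $\Phi_\sigma-u_\sigma$ and $U$ by $U-w$. The new values of $f_\sigma$ and $g_\nu$ are
\begin{gather*}
f_\sigma-(\Delta-\lambda_\sigma)u_\sigma-wY_\sigma-Uu_\sigma-w(\Phi_\sigma-Y_\sigma-u_\sigma),\\
g_\nu-(u_\alpha,\Phi_\beta)-(\Phi_\alpha,u_\beta)+(u_\alpha,u_\beta).
\end{gather*}
By \eqref{lin1}, \eqref{lin2} and \eqref{small}, the new value of $\mathsf e$ is at most $CL^{-2}\mathsf e+CL^{-3K/2}$. The bound \eqref{small} persists with a larger constant. We perform this step $K$ times, starting with $s=1/4$ and increasing $s$ by $1/(5K)$ each time. For large $L$ we then have
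\[
\|f_\sigma^0+f_\sigma\|\le L^{-K},\qquad |g_\nu|\le L^{-K}.
\]

\emph{The new system.}
Put $V'=V+W+U$. The three terms have disjoint supports, and $\|U\|_1\le L^{-2}$ by \eqref{small}. Thus $V'$ satisfies Definition~\ref{Dsys}(a) at the scale $L'$, and $\|V'-V\|_p\le L^{-\gamma/2}$ for large $L$.

By Lemma~\ref{Lcarl} and \eqref{K}, there are real $v_\sigma$, supported in $B_{(L')^2+1}$, with
\[
(\Delta+V'-\lambda_\sigma)v_\sigma=f_\sigma^0+f_\sigma\ \text{ on }B_{(L')^2},\qquad
\|v_\sigma\|\le C(L')^{-N_0-2}.
\]
Set $\psi_\sigma'=\epsilon_\sigma(\one_{B_{(L')^2+1}}\Phi_\sigma-v_\sigma)$. This gives (b). By Proposition~\ref{Pwkb}(c) and \eqref{scales},
\[
\|\one_{|x|>L'}\psi'_\sigma\|\le CL_2^{-N}(L')^d+\|v_\sigma\|\le C(L')^{-N_0-2}.
\]
Also, $\psi'_\sigma-\psi_\sigma$ differs from $\epsilon_\sigma\one_{B_{L'}}X_\sigma$ by $O(L^{-2})$ in norm, and the latter vector has norm $t_\sigma$. Finally,
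\[
(\psi_\alpha',\psi_\beta')=\epsilon_\alpha\epsilon_\beta g_\nu+O\bigl((L')^{-N_0-2}\bigr)=O\bigl((L')^{-N_0-2}\bigr).
\]
All assertions follow if $L_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We apply Proposition~\ref{Pstep} successively at the scales $L=L_*,L_*^A,L_*^{A^2},\dots$. We take $L_*$ so large that, summed over these scales, $\sum L^{-\gamma/2}<\varepsilon$ and $\sum3/L<1/2$. Two operations are used.

\emph{Refining} is an application of Proposition~\ref{Pstep} with all $t_\sigma=1/L$. It keeps the energies and moves each vector by at most $2/L$. It can be repeated indefinitely, because $\cU$ and $L_0$ stay the same.

\emph{Splitting} starts from algebraically independent energies $E_1,\dots,E_n$, a potential, and vectors $\psi_1,\dots,\psi_n$ with norms in $[\frac12,\frac32]$. These are assumed to satisfy Definition~\ref{Dsys}(a)--(c) at a scale $L\ge L_0(E_1,\dots,E_n)$. Then $\psi_\alpha=\psi_\nu$, $\psi_\beta=0$ is an $L$-system at $(E_\sigma)$. Apply Proposition~\ref{Pstep} with $t_\alpha=1/L$ and $t_\beta=1$. Rescale $\psi'_\beta$ to have the same norm as $\psi'_\alpha$, and replace the pair by
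\[
(\psi_\alpha'+\psi_\beta')/\sqrt2,\qquad(\psi_\alpha'-\psi_\beta')/\sqrt2.
\]
These vectors are orthogonal, and their norms differ from $\|\psi_\nu\|$ by less than $3/L$. Since twins have equal energies, we still have an $L'$-system, with strict inequalities in (c) and (d).

Now move the $2n$ energies slightly within $\cU$, so that they become algebraically independent. Lemma~\ref{Lcarl} restores (b) by a correction whose norm tends to zero with the displacement. For a small enough displacement, we obtain an $L'$-system at the new energies, the correction is less than $1/L$, and the bound $3/L$ above persists. This completes the splitting.

To start, choose a transcendental $E_1$ in the interior of $J$ and require $L_*\ge L_0(E_1)$. Apply Proposition~\ref{Pstep} to the zero system with $t_\sigma=1$, and keep one of the two resulting vectors. This is generation $0$.

Generation $m\ge1$ has $2^m$ energies. It is obtained from generation $m-1$ by splitting and then refining. We refine until the scale $L$ exceeds both the threshold $L_0$ needed to split the new energies and the number $4^m/\delta_m$, where $\delta_m$ is the least distance between them. All norms stay in $[\frac12,\frac32]$ by the choice of $L_*$.

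We attach the interval $J$ to $E_1$. In each splitting we keep the two new energies in the interior of the interval of their parent. We then surround them by disjoint closed subintervals of it, of length at most $4^{-m}$. These nested intervals define a Cantor set $\mathcal C\subset J$ of Lebesgue measure zero.

The potentials converge in $\ell^p$ to a potential $V$ with $\|V\|_p<\varepsilon$ and $|x||V|\le C_0$. Let $H=\Delta+V$. Denote by $\lambda_{m,j}$ and $\psi_{m,j}$ the energies and vectors at the end of generation $m$, and put
\[
f_m=2^{-m/2}\sum_{j=1}^{2^m}\psi_{m,j}.
\]
The rotation in a splitting does not change this normalized sum. Hence a step at scale $L$ in generation $m$ changes it by at most $C2^{m/2}/L$. The scales grow doubly exponentially, so $f_m$ converges to a vector $f$.

Let $L$ be the scale at the end of generation $m$. All later changes of the potential are supported outside $B_L$. Definition~\ref{Dsys}(b),(c) thus give $\|(H-\lambda_{m,j})\psi_{m,j}\|\le C/L\le C4^{-m}$, with $C$ independent of $m$. Consequently
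\[
|(\psi_{m,j},\psi_{m,l})|\le C/(L\delta_m)\le C4^{-m},\qquad j\ne l.
\]
For every polynomial $P$ it follows that
\[
(f_m,P(H)f_m)=2^{-m}\sum_j\|\psi_{m,j}\|^2P(\lambda_{m,j})+O(2^{-m}).
\]
The spectral measure of $f$ is therefore the weak limit of the measures with masses $2^{-m}\|\psi_{m,j}\|^2$ at the points $\lambda_{m,j}$. It is supported on $\mathcal C$, and it gives each interval of generation $m$ a mass between $\frac14\,2^{-m}$ and $\frac94\,2^{-m}$. Hence it is non-zero, singular, and has no atoms.
\end{proof}

\appendix

\section{Decay estimates for the Fermi surfaces}\label{AppA}

\begin{proposition}\label{Pdecay}
Let $I\subset\R\setminus\Z$ be compact and $\eta\in C^\infty(\T^d)$. For $\lambda\in I$ and $x\in\Z^d$ with $|x|\ge2$,
\[
\Bigl|\int_{\Sigma_\lambda}e^{ix\cdot k}\eta(k)\frac{dS(k)}{|\nabla h(k)|}\Bigr|\le C|x|^{1-p_d},
\]
with an additional factor $\log|x|$ if $d=5$.
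\end{proposition}

\begin{proof}
\emph{Case I: $d\ge5$.}
Multiplying $\eta$ by a smooth function convolves the integral with a rapidly decreasing sequence. We may therefore assume that $\eta=\prod_j\eta_j(k_j)$ has small support meeting $h^{-1}(I)$. The integral is then a constant multiple of
\[
\int_\R e^{it\lambda}\prod_{j=1}^dK_j(t)\,dt,\qquad K_j(t)=\int_\T e^{ix_jk-it\cos k}\eta_j(k)\,dk.
\]
Since $I$ contains no integer, there is an index $j$ with $\sin k\cos k\ne0$ on $\supp\eta_j$. For this index $K_j(t)=O(|t|^{-1/2})$. By non-stationary phase, only times $|t|$ comparable to $r=|x|$ matter. The Bessel function estimate \cite[Prop.~A.3]{KM} gives
\[
|J_l(t)|\le C|t|^{-1/4}\bigl(|t|^{1/3}+\bigl||t|-|l|\bigr|\bigr)^{-1/4},\qquad |t|\ge1.
\]
By convolution, the same bound with $l=x_j$ holds for the other $d-1$ factors $K_j$. H\"older's inequality now bounds the integral by
\[
Cr^{-\frac12-\frac{d-1}4}\int_0^{Cr}(r^{1/3}+s)^{-\frac{d-1}4}\,ds.
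\]
This is $O(r^{-(2d-1)/6})$ for $d\ge6$, and $O(r^{-3/2}\log r)$ for $d=5$.

\emph{Case II: $d=3,4$.}
Fix $k^0\in\Sigma_\lambda$, $\lambda\in I$, and put $c_j=\cos k_j^0$. We claim that the critical point $k^0$ of the height function $\nabla h(k^0)\cdot k$ on $\Sigma_\lambda$ has multiplicity at most $d$. By Lagrange's method, this multiplicity is the sum of the orders of vanishing of $h-\lambda$ along the branches of the curve $\nabla h(k)=t\nabla h(k^0)$ through $(k^0,1)$. If $c_j\ne0$, then on this curve
\[
\cos k_j=c_j\sqrt{1+a_j(1-t^2)},\qquad a_j=\tan^2k_j^0.
\]
Let $m$ be the number of vanishing $c_j$. Then $m\le d-1$, because $\lambda\ne0$.

If $m=0$, there is one branch. An order larger than $d$ would give $\sum_jc_ja_j^l=0$ for $l=1,\dots,d$. By Vandermonde's determinant, $\lambda=\sum_{a_j=0}c_j$ would then be an integer.

If $m\ge1$, we may assume by reflection that the $m$ coordinates in question are $-\pi/2+\xi_j$. There are $2^{m-1}$ branches, given by $\xi_j=\pm\xi$ and $t=\cos\xi$. On each of them
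\[
h-\lambda=l\sin\xi+\tfrac12\xi^2\sum_{c_j\ne0}c_ja_j+O(\xi^4),
\]
where $l$ is the sum of the $m$ signs. For $m=1$ and $m=3$ the number $l$ is odd, so the multiplicities are $1$ and $4$. For $m=2$, one branch has $l=0$. There $\sum c_ja_j$ equals $1/\lambda-\lambda$ if $d=3$, and $\lambda(1/(c_1c_2)-1)$ if $d=4$, where $c_1,c_2$ are the non-zero cosines. Neither vanishes for $\lambda\notin\Z$, so the multiplicity is $3$. The claim follows.

A critical point of multiplicity at most $3$ has type $A_1$, $A_2$ or $A_3$. Multiplicity $4$ adds the types $A_4$ and $D_4$, see \cite{AGV}. By Duistermaat's theorem on simple singularities \cite[Sect.~4]{Du}, an oscillatory integral in $d-1$ variables, localized near such a point, is $O(r^{\beta-(d-1)/2})$, uniformly under small smooth deformations of the phase. Here $\beta=\frac12-\frac1{l+1}$ for $A_l$, and $\beta=\frac13$ for $D_4$. We obtain $O(r^{-3/4})$ for $d=3$ and $O(r^{-7/6})$ for $d=4$. Compactness in $k^0$, $\lambda$ and $x/|x|$ finishes the proof.
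\end{proof}

\section{A weighted discrete estimate}\label{AppB}

The proof below uses the commutator method of Froese and Herbst \cite{FH}, with a polynomial weight.

\begin{lemma}\label{Lcarl}
Let $C_0>0$. There are an integer $\tau\ge1$ and constants $r_0,C$, depending only on $d$, $J$ and $C_0$, with the following property. Let $V$ be real, with $V=0$ on $B_{r_0}$ and $|V|\le C_0/|x|$. Let $\lambda\in J$ and $r\ge r_0$. For every real $f\in\ell^2$ there is a real $u$, supported in $B_{r+1}$, such that
\[
(\Delta+V-\lambda)u=f\ \text{ on }B_r,\qquad \|u\|\le Cr^{\tau+1}\|f\|.
\]
\end{lemma}

\begin{proof}
Put $\varrho=(r_0^2+|x|^2)^{1/2}$, $v_j=\partial_jh(D)$ and $\mathsf A=\frac12\sum_j(x_jv_j+v_jx_j)$. Then $i[\Delta,\mathsf A]=|v|^2$. For finitely supported $\varphi$, let $g=\varrho^\tau(\Delta+V-\lambda)\varrho^{-\tau}\varphi$. If $r_0\ge\tau$, then
\[
\varrho(x)^\tau\varrho(x\pm e_j)^{-\tau}=1\mp\tau x_j\varrho^{-2}+O(\tau^2\varrho^{-2}).
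\]
Therefore
\[
g=(\Delta-\lambda)\varphi+i\tau\varrho^{-2}\mathsf A\varphi+\varrho^{-1}Q\varphi,\qquad \|Q\|\le2C_0+C\tau^2/r_0.
\]
We shall take $r_0$ so large that $\|Q\|\le2C_0+1$. The imaginary part of $(\mathsf A\varphi,g)$ gives
\[
\tfrac12(\varphi,|v|^2\varphi)+\tau\|\varrho^{-1}\mathsf A\varphi\|^2
\le\|\varrho^{-1}\mathsf A\varphi\|\bigl(\|\varrho g\|+\|Q\|\|\varphi\|\bigr).
\]
Since $\varrho^{-1}\mathsf A$ is bounded, uniformly in $r_0$, we obtain
\begin{align*}
(\varphi,|v|^2\varphi)&\le\frac1{2\tau}\bigl(\|\varrho g\|+\|Q\|\|\varphi\|\bigr)^2,\\
\|(\Delta-\lambda)\varphi\|&\le\|g\|+Cr_0^{-1}(\tau+\|Q\|)\|\varphi\|.
\end{align*}
The function $|\nabla h|^2+(h-\lambda)^2$ has a positive lower bound, uniformly in $\lambda\in J$. Choosing first $\tau$ and then $r_0$ large, we conclude that $\|\varphi\|\le C\|\varrho g\|$.

Replacing $\varphi$ by $\varrho^\tau\varphi$, we get $\|\varphi\|\le Cr^{\tau+1}\|(\Delta+V-\lambda)\varphi\|$ for all $\varphi$ supported in $B_r$. The adjoint of $\Delta+V-\lambda\colon\ell^2(B_r)\to\ell^2(B_{r+1})$ therefore has a right inverse of norm at most $Cr^{\tau+1}$, which is the assertion.
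\end{proof}

\end{document}
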